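\documentclass[11pt]{amsart}
\usepackage{amssymb,booktabs}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Fg}{\mathcal{F}_{g}}
\newcommand{\Fgn}{\mathcal{F}_{g,n}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\w}{\omega}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Canonical rings of moduli spaces of pointed $K3$ surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Fgn$ be the moduli space of $n$-pointed $K3$ surfaces of genus $g$. We identify the canonical ring of a smooth projective model of $\Fgn$ with an explicit ring of orthogonal modular forms. For every $g$ we find the number $n(g)$ such that $\Fgn$ is uniruled exactly when $n<n(g)$, and we show that the Kodaira dimension is $19$ when $n>n(g)$. For $g\le 22$ the Kodaira dimension at $n=n(g)$ is $0$, except in genus $12$, where it is $6$.
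\end{abstract}

\maketitle

\section{Introduction}

Let $\Fg=\Gamma_g\backslash\D_g$ be the moduli space of primitively polarized $K3$ surfaces of genus $g\geq2$, rational double points being allowed, and let $\Fgn$ be the space of such surfaces with $n$ marked points. Ma \cite{Ma} proved, for $n\geq1$ and $(g,n)\ne(2,1)$, that $m$-canonical forms on the regular locus of $\Fgn$ correspond to modular forms of weight $(19+n)m$ and character $\det^m$ vanishing to order $\geq m$ along the $(-2)$-Heegner divisor $\HH$. For $m=1$ he showed that the forms which extend to a smooth projective model are the cusp forms. For $m>1$ his extension result assumes that $\Fgn$ has a suitable compactification with canonical singularities. We solve the extension problem for all $m$, and then find the transition point of the birational type of $\Fgn$ in every genus.

At a $0$-dimensional cusp, a modular form has a Fourier expansion $\sum a(\nu)e^{2\pi i(\nu,Z)}$ indexed by the dual of a hyperbolic lattice $M$. We call the form \emph{$m$-admissible} if it vanishes to order $\geq m$ along $\HH$ and, at every such cusp,
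\begin{equation}\label{eq:cusp}
(\nu,x)\geq m\quad\text{whenever $a(\nu)\neq0$ and $x\in M\setminus\{0\}$ lies in the closed positive cone.}
\end{equation}
For $m=1$, \eqref{eq:cusp} is the definition of a cusp form. Let $S_k(\Gamma_g,\chi)^{[m]}$ be the space of $m$-admissible forms of weight $k$ and character $\chi$.

\begin{theorem}[\S\ref{sec:ring}]\label{thm:ring}
Let $n\geq1$ and $(g,n)\neq(2,1)$. For a smooth projective model $X$ of $\Fgn$, Ma's correspondence gives an isomorphism of graded rings
\[
\bigoplus_{m}H^0(X,K_X^{\otimes m})\;\simeq\;\bigoplus_{m}S_{(19+n)m}(\Gamma_g,{\det}^m)^{[m]}.
\]
When $g\leq48$, condition \eqref{eq:cusp} follows from the vanishing along $\HH$.
\end{theorem}

A cusp form $F$ of character $\det$ is $1$-admissible, so the product of $F^m$ with any modular form is $m$-admissible. Since all the forms in the theorem come from the $19$-dimensional base, we obtain the following.

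\begin{corollary}\label{cor:19}
If $\Gamma_g$ has a nonzero cusp form of weight $k$ and character $\det$, then $\kappa(\Fgn)=19$ for all $(g,n)$ as in Theorem \ref{thm:ring} with $n>k-19$.
\end{corollary}

We define $n(g)$ by the table below, and put $n(g)=0$ for all other $g$. We allow $n=0$, with $\F_{g,0}=\Fg$.

\begin{center}\small
\begin{tabular}{c*{15}{c}}\toprule
$g$&2&3&4&5&6&7&8&9&10&11&12&13&14&15&16\\
$n(g)$&56&35&30&21&23&16&15&14&14&9&14&9&9&8&7\\ \midrule
$g$&17&18&19&20&21&22&23&24&25&26&27&28&29&30&31\\
$n(g)$&6&8&5&6&5&6&3&5&4&3&4&4&2&4&1\\ \midrule
$g$&32&33&34&35&36&37&38&39&40&42&45&46&48\\
$n(g)$&3&2&3&1&2&1&1&1&1&2&1&1&1\\ \bottomrule
\end{tabular}
\end{center}

\begin{theorem}[\S\ref{sec:transition}]\label{thm:transition}
Let $g\geq2$ and $n\geq0$. Then $\Fgn$ is uniruled if $n<n(g)$, has $\kappa\geq0$ if $n=n(g)$, and has $\kappa=19$ if $n>n(g)$. In particular, $\Fg$ is uniruled if and only if $g\leq40$ or $g=42,45,46,48$.
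\end{theorem}

\begin{theorem}[\S\ref{sec:transition}]\label{thm:value}
We have $\kappa(\F_{g,n(g)})=0$ for $g\leq22$, $g\neq12$, and $\kappa(\F_{12,14})=6$.
\end{theorem}

Thus $\kappa(\Fgn)$ is determined for all $n$ when $g\leq22$. For larger $g$ we do not determine it at the single value $n=n(g)$; for $g\geq63$ that value is $19$ by \cite{GHS}.

For $g\leq22$ the numbers $n(g)$ are those of \cite{Ma}, where $\kappa(\F_{g,n(g)})\geq0$ is proved by quasi-pullback of the Borcherds form $\Phi_{12}$, and where the bound is shown to be sharp for $g=3,4,6,12,20$. In genus $11$, Barros-Mullane \cite{BM} proved $\kappa(\F_{11,9})=0$ and Farkas-Verra \cite{FV} proved $\kappa(\F_{11,11})=19$. The inequality $\kappa(\Fg)\geq0$ for the genera with $n(g)=0$ is due to Gritsenko-Hulek-Sankaran \cite{GHS}, so Theorem \ref{thm:transition} shows that their list is complete. Results in the other direction have mostly come from projective models of the general $K3$ surface of a given genus, as in the work of Mukai and of Farkas-Verra (see \cite{Ma}, and \cite{Me} for a recent model in genus $21$).

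We use projective models only in genus $\leq12$. Anticanonical pencils with reducible base curve on Fano threefolds sweep out Noether-Lefschetz loci, and these loci occur again in higher genus. A modular form of small weight must vanish along them, and the volume formula for Heegner divisors then shows that it has too many zeros. The volume of $\HH$ has been used to bound the Kodaira dimension by Peterson \cite{Pe} and in \cite{BBFW}. The use of forced vanishing along a divisor is familiar from slope problems for curves and abelian varieties; see \cite{FP} and Wang's work \cite{Wa} on $\mathcal{A}_6$. Corollary \ref{cor:19} is the analogue of the low weight cusp form trick of \cite{GHS}.

Theorem \ref{thm:ring} is proved in \S\ref{sec:ring}. In \S\ref{sec:slope} we introduce the slope of a lattice and give two lower bounds for it. They are evaluated for lattices of rank $2$ in \S\ref{sec:tables}, and applied to $\Fg$ in \S\ref{sec:transition}.

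\section{The canonical ring}\label{sec:ring}

In this section we prove Theorem \ref{thm:ring}. The local estimate on which it rests will be needed again in \S\ref{ssec:pencil}, so we begin with a general lattice.

\subsection{A local estimate}

Let $T$ be an even lattice of signature $(2,b)$ with $b\geq17$, and let $\D_T$ be its period domain, $\Gamma_T=\tilde{\rm O}^+(T)$, and $\lambda$ the tautological line bundle. A \emph{root} is a vector of norm $-2$, and $\HH\subset\D_T$ is the union of the hyperplanes orthogonal to roots. The reflections in $\Gamma_T$ are exactly those in roots. Modular forms will be nonzero, with character a power of $\det$. At the cusp given by a primitive isotropic line $I$, the translation lattice is $M=I^\perp/I$, and admissibility is defined as above.

Take a toroidal compactification with regular fans. It is covered by charts $\U/G$, where $\U$ is smooth with coordinates $z_1,\dots,z_b$ and $G$ is finite. The bundle $\lambda$ extends to $\U$, and the Petersson norm of a frame $s$ has at most logarithmic growth. The log canonical bundle of $\U$ is $\lambda^{\otimes b}\otimes\det$, and the order of a modular form along the boundary divisor of a primitive $x\in M$ is $\min(\nu,x)$. Hence an $m$-admissible form $F$ of weight $w$ can be written as
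\[
F=f\cdot(dz)^{\otimes m}\otimes s^{\otimes (w-bm)},\qquad dz=dz_1\wedge\dots\wedge dz_b,
\]
where $f$ is holomorphic on $\U$ and vanishes to order $\geq m$ along $\HH$.

The \emph{age} of a linear map with eigenvalues $e^{2\pi ia_j}$, $0\leq a_j<1$, is $\sum a_j$.

\begin{lemma}\label{lem:age}
Let $\gamma\in G$ act nontrivially on $\U$, with age $<1$ at a fixed point. Then $\gamma$ acts as an involution fixing a divisor $Z$. Either $Z\subset\overline{\HH}$, or $\gamma$ acts on $\lambda|_Z$ by $-1$.
\end{lemma}

\begin{proof}
At a point of $\D_T$, it is proved in \cite[\S2.1]{GHS} that such a $\gamma$ is plus or minus a reflection of $T$, which gives the assertion.

Suppose that the point lies over a cusp $I$. Then $\gamma$ acts on $I$ and on $\lambda$ by a sign $\epsilon$, and on the torus by $\epsilon\gamma|_M$ followed by a translation. It permutes the rays of a regular cone. A cycle of length $l$ contributes at least $(l-1)/2$ to the age, and the action tangent to the stratum is real. So the age is at least half the rank of $\epsilon\gamma|_M-1$, and this rank is $\leq1$. Thus $\gamma^2$ is trivial on $I$ and $M$, and hence trivial in $G$. An involution of age $<1$ fixes a divisor $Z$. Let $\epsilon=1$. If $Z$ were the boundary divisor of $x$, then $\gamma$ would be trivial on $x$ and $M/\Z x$, hence on $M$, and so trivial in $G$. Therefore $Z$ meets the interior, and $Z\subset\overline{\HH}$ by the first case.

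Finally, suppose that the point lies over the cusp of an isotropic plane $J$. If $\gamma|_J=\pm1$, we apply the previous case to a line $I\subset J$. Otherwise $\gamma$ acts along the $(b-2)$-dimensional abelian fiber by a real matrix times a root of unity of order $3$, $4$ or $6$. Its age is then at least $(b-2)/6>1$.
\end{proof}

Let $p\colon B\dashrightarrow\Gamma_T\backslash\D_T$ be a dominant rational map from a smooth variety, and let $P=\{t=0\}$ be a prime divisor of $B$. Near a general point of $P$, the map $p$ lifts to some $\U$ after extracting a root of $t$. Let $\gamma\in G$ be the monodromy, and choose $s$ and the $z_i$ to be eigenvectors of $\gamma$. We consider the multivalued tensor $\Phi=p^*(f\,(dz)^{\otimes m})$.

\begin{lemma}\label{lem:local}
One of the following holds near a general point of $P$.

{\rm(a)} $\Phi$ is bounded.

{\rm(b)} $\Phi=O(|t|^{-m/2})$, $\gamma s=-s$, and $-1\notin\Gamma_T$.
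\end{lemma}

\begin{proof}
We have $p^*z_i=t^{a_i}g_i$ with $g_i$ holomorphic and $0\leq a_i<1$. So $p^*dz=O(|t|^{\sum a_i-1})$, and $p^*dz$ is holomorphic if all $a_i$ vanish. We may therefore assume that $\gamma$ is as in Lemma \ref{lem:age}, with $Z=\{z_1=0\}$. If $Z\subset\overline{\HH}$, then $z_1^m$ divides $f$ and (a) holds. Otherwise (b) holds, since if $-1\in\Gamma_T$ we could apply Lemma \ref{lem:age} to $-\gamma$.
\end{proof}

\subsection{Proof of the isomorphism}

Let $F$ be a modular form for $\Gamma_g$, and let $\Omega$ be the corresponding $m$-canonical form on the regular locus of $\Fgn$. In the notation above, Ma's correspondence is
\[
\Omega=f\cdot(dz\wedge s_1\wedge\dots\wedge s_n)^{\otimes m},
\]
where $s_i$ is $s$ viewed as a relative $2$-form on the $i$-th factor. The Petersson norm of $s$ is its $L^2$ norm on the fibers \cite[\S4.1]{Ma}.

Suppose that $\Omega$ is regular on $X$, and let $\{t=0\}\subset\U$ be the boundary divisor of a primitive $x\in M$. The monodromy around it is unipotent. By Friedman-Scattone \cite{FS} (see also \cite{HT} and \cite[\S7]{AE}), the family of $K3$ surfaces extends over a general point of this divisor, without base change, as a quasi-polarized Kulikov family. Its fibers are reduced, and $s$ generates its relative dualizing sheaf. The pullback of $\Omega$ to the smooth part of the $n$-fold fiber product is regular, so $f$ is regular along $t=0$. This is \eqref{eq:cusp}.

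Conversely, let $F$ be $m$-admissible, and let $D$ be a prime divisor of $X$. Over a dense open set of $\Fg$, the space $\Fgn$ is proper and has canonical singularities. Indeed, it is smooth there if $g>2$, and for $g=2$ it is the quotient by an involution whose fixed locus has codimension $n\geq2$. So we may assume that $D$ does not dominate $\Fg$. Then $D$ dominates a prime divisor $P=\{t=0\}$ on some smooth model $B$ of $\Fg$.

We use the following remark. \emph{If the push-forward of the measure $|\Omega|^{2/m}$ to $B$ has density $O(|\log|t||^c)$ near a general point of $P$, then $\Omega$ is regular along $D$.} Indeed, $|t|^{-2+\varepsilon}|\Omega|^{2/m}$ is then integrable near a general point of $D$ for each $\varepsilon>0$, so $\ord_D\Omega\geq m(\ord_Dt-1)\geq0$.

The push-forward is $|\Phi|^{2/m}\|s\|^{2n}$, so the remark settles case (a) of Lemma \ref{lem:local}. In case (b) we have $g>2$. Let $dy$ be a local frame of $K_B$. Then $\eta=t^{-1/2}dy\wedge s_1$ is a single-valued canonical form on the part of $\F_{g,1}$ over a punctured neighborhood of our point. It is $L^2$, so it extends holomorphically over the full neighborhood on every smooth model $X_1$ of $\F_{g,1}$. Choose $X_1$ so that $D$ dominates a divisor of $X_1$. The push-forward of $|\Omega|^{2/m}$ to $X_1$ is $O(\|s\|^{2n-2})|\eta|^2$, and the remark applies with $X_1$ in place of $B$. \qed

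\subsection{The case $g\leq48$}

From now on $d=g-1$. The next lemma completes the proof of Theorem \ref{thm:ring}.

\begin{lemma}\label{lem:auto}
Let $d\leq47$. A modular form $F$ for $\Gamma_g$ which vanishes to order $\geq m$ along $\HH$ is $m$-admissible.
\end{lemma}

\begin{proof}
Fix $M$ and $x$ as in \eqref{eq:cusp}. Choose $y\in M$ in the interior of a Weyl chamber whose closure contains $x$. Call $u\in M$ \emph{effective} if $u^2\geq-2$ and $(u,y)>0$. Among the $\nu$ with $a(\nu)\ne0$ which minimize $(\nu,x)$, take one which minimizes $(\nu,y)$. We show by induction on $(u,y)$ that $(\nu,u)\geq m$ for every effective $u$. The case $u=x$ is the lemma.

Let $u$ be a root. Then $F$ vanishes to order $\geq m$ along the hyperplanes $(u,Z)\in c+\Z$ for some $c$. So $\sum_ja(\nu+ju)\zeta^j$ has a nonzero root of multiplicity $\geq m$. Only $j\geq0$ occurs, by the choice of $\nu$, and only $j\leq(\nu,u)$ occurs, by reflection in $u$. Hence $(\nu,u)\geq m$.

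Let $u^2\geq0$. By induction we may assume that $u$ is primitive and lies in the closed chamber, and it is enough to write $u$ as a sum of two effective vectors.

If $u^2=0$, then $u^\perp/u$ is negative-definite of rank $17$ with the discriminant form of $\langle-2d'\rangle$ for some $d'\leq d$. It is therefore the orthogonal complement of a vector of norm $2d'$ in $II_{1,17}$. The Weyl vector of $II_{1,17}$ has norm $620$ \cite[Chapter 27]{CS}, so every vector of positive norm $<620$ is orthogonal to a root. A suitable lift $\alpha\in u^\perp$ of this root has $\alpha$ and $u-\alpha$ effective.

If $u^2=2t>0$, the projection of $M$ to $u^\perp_\Q$, with its sign reversed, is a positive lattice of rank $18$ and determinant $\leq47/t$. By Rogers' bound its center density is $<0.187$ \cite[Table 1.2]{CS}. So it has a nonzero vector of norm $<4$ if $t\geq2$, and of norm $<9/2$ if $t=1$. Up to sign this vector lifts to $D\in M$ with $0\leq(D,u)\leq t$. If the norm is $<4$, then $D^2\geq-2$ and $(u-D)^2\geq-2$. Thus $D$ and $u-D$ are effective, after a change of sign if $(D,u)=0$. Otherwise $t=1$, $(D,u)=0$ and $D^2=-4$. Then $u\pm D$ are effective roots, and $(\nu,2u)\geq2m$.
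\end{proof}

\section{Slopes}\label{sec:slope}

Let $S$ be an even lattice of signature $(1,\rho-1)$ with $\rho\leq3$. Embed it primitively in the $K3$ lattice and put $T=S^\perp$ and $b=20-\rho$. We define the \emph{slope} of $S$ by
\[
\sigma(S)=\inf\{\,w/m\mid\text{$\Gamma_T$ has an $m$-admissible form of weight $w$, $m\geq1$}\,\}.
\]
Like $T$, it depends only on the genus of $S$. We write $\sigma_g=\sigma(\langle2d\rangle)$.

\begin{proposition}\label{prop:uniruled}
If $g\leq48$ and $19+n<\sigma_g$, then $\Fgn$ is uniruled.
\end{proposition}

\begin{proof}
We may exclude $\F_{2,1}$, which is fibered in planes. Let $X$ be a smooth projective model mapping to the Baily-Borel compactification. If $X$ is not uniruled, $K_X$ is pseudo-effective \cite{BDPP}. The general fiber has a minimal model with torsion canonical class, so $X$ has a good minimal model over the base \cite[Theorem 2.12]{HX}. Its canonical class is the pullback of a $\Q$-divisor $A$ on a birational model of $\Fg$, and $A$ is pseudo-effective. Then $A+\varepsilon\lambda$ is big for every rational $\varepsilon>0$, so some multiple $m(K_X+\varepsilon\lambda)$ is effective. Pulling back to the family over $\D_g$, which is ramified along $\HH$, we obtain as in \cite[\S4.2]{Ma} a modular form of weight $(19+n+\varepsilon)m$ vanishing to order $\geq m$ along $\HH$. By Lemma \ref{lem:auto}, $\sigma_g\leq19+n$.
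\end{proof}

\subsection{Heegner divisors}

Let $\rho\leq2$ and $\delta=|\det S|$. An \emph{extension} of $S$ is an even hyperbolic lattice $S'=S+\Z D$ of rank $\rho+1$. Up to isomorphism over $S$, it is determined by $\delta'=|\det S'|$ and the class $\pm\mu\in S^\vee/S$ of $(D,\cdot)$. Its primitive embeddings in the $K3$ lattice define a union of hyperplanes $Z(S')\subset\D_T$. Distinct extensions have no hyperplane in common, and $Z(S\oplus\langle-2\rangle)\subset\HH$.

\begin{lemma}\label{lem:restrict}
Let $F$ be $m$-admissible of weight $w$, with vanishing order $a$ along a hyperplane of $Z(S')$. Its leading Taylor coefficient there is $m$-admissible of weight $w+a$. In particular $a\geq\sigma(S')m-w$.
\end{lemma}

\begin{proof}
Put $T'=(S')^\perp$. The coefficient is the usual quasi-pullback, a form of weight $w+a$ for $\Gamma_{T'}$, and it inherits the vanishing along the mirrors of the roots of $T'$. At a cusp $I\subset T'$ it is a normal derivative of the Fourier series of $F$. So its exponents are restrictions of those of $F$ to the sublattice $(I^\perp\cap T')/I$ of $M$, and \eqref{eq:cusp} persists.
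\end{proof}

Put $c_1=211.8$ and $c_2=263.7$, and define
\[
\vol(S')=\frac{c_\rho}{\sqrt\delta}\Bigl(\frac{\delta'}{2\delta}\Bigr)^{b/2}\quad\text{if $2\mu\neq0$,}\qquad\text{and half of this if $2\mu=0$.}
\]

\begin{lemma}\label{lem:volume}
If a modular form of weight $w$ vanishes to order $\geq a_i\geq0$ along $Z(S_i')$ for distinct extensions $S_i'$, then $w\geq\sum a_i\vol(S_i')$.
\end{lemma}

\begin{proof}
Normalize the degree of divisors against $\lambda^{b-1}$ on the Baily-Borel compactification so that the divisor of a form of weight $w$ has degree $w$. The hyperplanes of $Z(S')$ are orthogonal to the primitive vectors of $T^\vee$ of class $\pm\mu$ and norm $-\delta'/\delta$. By the volume formula \cite{Ku}, \cite{BK}, the degree of $Z(S')$ is
\[
\frac{(2\pi)^{1+b/2}}{\Gamma(1+b/2)\sqrt\delta}\Bigl(\frac{\delta'}{2\delta}\Bigr)^{b/2}\prod_p\alpha_p,
\]
halved if $2\mu=0$, where $\alpha_p$ is the local density of such vectors of class $\mu$. The lattice $T\otimes\Z_p$ has a summand $U^{\oplus r}$ with $r=11-\rho$. On this summand the primitive vectors of any given even norm have density $\geq1-p^{-r}$. So $\prod\alpha_p\geq1/\zeta(r)$, and the constant is at least $212.10/\zeta(10)>c_1$ or $264.26/\zeta(9)>c_2$.
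\end{proof}

The two lemmas give our first bound. For distinct extensions $S_i'$ other than $S\oplus\langle-2\rangle$,
\begin{equation}\label{eq:volume}
\sigma(S)\;\geq\;\frac{c_\rho/(2\sqrt\delta)+\sum_i\sigma(S_i')\vol(S_i')}{1+\sum_i\vol(S_i')}.
\end{equation}

\subsection{Anticanonical pencils}\label{ssec:pencil}

For each $d$ in the next table we consider the family of smooth Fano threefolds $V$ of Picard number $1$ and index $\iota$ whose anticanonical $K3$ surfaces have primitive polarization of degree $2d$. We put $\tau_d=22+\iota^2d+h^{2,1}(V)$.

\begin{center}
\begin{tabular}{c*{9}{c}}\toprule
$d$&2&3&4&5&6&7&8&9&11\\ \midrule
$\iota$&4&3&2&2&1&1&1&1&1\\
$h^{2,1}$&0&0&2&0&7&5&3&2&0\\
$\tau_d$&54&49&40&42&35&34&33&33&33\\ \bottomrule
\end{tabular}
\end{center}

The \emph{discriminant} of a lattice of rank $2$ is $\Delta=-\det$. We use two known facts.

(M) A smooth polarized $K3$ surface $(Y,H)$ of degree $2d$ is an anticanonical divisor of some such $V$, provided that every rank $2$ sublattice of ${\rm Pic}(Y)$ containing $H$ has $\Delta>4d$. This follows from \cite{SD} for $d\leq4$. For $d\geq5$ it is Mukai's theorem on Brill-Noether general $K3$ surfaces \cite{Mu}, together with the list of the excluded Noether-Lefschetz divisors in \cite[\S2]{GLT}.

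(B) The forgetful map $(V,Y)\mapsto(Y,H)$ of moduli stacks is smooth of relative dimension $h^{2,1}(V)$ (Beauville \cite{Be}).

\begin{proposition}\label{prop:pencil}
Let $H\in S$ be a primitive vector of norm $2d$, with $d$ as in the table, such that every rank $2$ sublattice containing $H$ has $\Delta>4d$. Suppose that $\iota H=A_1+\dots+A_\rho$, where the $A_i\in S$ are linearly independent, $A_i^2\geq-2$ and $(H,A_i)>0$. Then
\[
\sigma(S)\geq\tau_d-\sum_{i<j}(A_i,A_j).
\]
If $\rho=1$, the ratio of two $m$-admissible forms of weight $\tau_dm$ and the same character is constant on $|-K_V|$ for general $V$.
\end{proposition}

\begin{proof}
\emph{Step 1: a family of rational curves.} Let $Y$ have Picard lattice $S$, with $H$ ample. By (M) it lies on some $V$. By Riemann-Roch, $\dim|A_i|\geq A_i^2/2+1$. Any choice of $C_i\in|A_i|$ makes $\sum C_i$ the base scheme of a pencil $\ell\subset|-K_V|$ through $Y$. Every smooth member of $\ell$ contains the $C_i$ as divisors, so it is again $S$-polarized. The pairs $(V,Y)$ have finite automorphism groups. Varying $(V,Y,C_i)$ and using (B), we obtain a smooth variety $\mathcal L$ parametrizing pairs $(V,\ell)$, each isomorphism class at most finitely often, whose tautological $\proj^1$-bundle $\mathcal P\to\mathcal L$ satisfies
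\[
\dim\mathcal P=b+h,\qquad h\geq h^{2,1}(V)+\sum_i(A_i^2/2+1).
\]
The period map $p\colon\mathcal P\dashrightarrow\Gamma_T\backslash\D_T$ is dominant.

The hypothesis on $H$ gives $|\det S|>2^\rho$, so $-1\notin\Gamma_T$ and $\Gamma_T$ acts generically freely. It follows that $p$ is nonconstant on a general $\ell$. Otherwise the monodromy would be trivial, and $V$ would carry a holomorphic $2$-form.

\emph{Step 2: the kernel of $dp$.} Let $\mathcal K\subset T_{\mathcal P}$ be the saturated kernel of $dp$, which has rank $h$. We claim that $H^0(\ell,\mathcal K|_\ell)=0$ for general $\ell$. If not, after shrinking $\mathcal L$ there is a nonzero vector field on $\mathcal P$ lying in $\mathcal K$. By Step 1 it projects nontrivially to $\mathcal L$. Its flow gives a nonconstant family $(V_u,\ell_u)$ with isomorphisms $\ell_0\simeq\ell_u$ preserving $p$. By the Torelli theorem, the total spaces of these pencils are birational over $\ell_0$.

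Since the base curve lies on a smooth member, the singularities of each total space have the form $tz=\phi(x,y)$ and are canonical. The canonical class is trivial over $\ell_0$. So the $\Q$-factorial terminalizations $X_u$ are minimal models over $\ell_0$, and are isomorphic in codimension $1$. Hence $(V_u,\ell_u)$ is recovered from $X_0\to\ell_0$ and the section ring of a divisor class on $X_0$. The class group of $X_0$ is countable, which is a contradiction.

The claim gives $\deg\mathcal K|_\ell\leq-h$. As $\deg T_{\mathcal P}|_\ell=2$, the saturated subsheaf $\mathcal N=\det(T_{\mathcal P}/\mathcal K)^\vee\subset\Omega^b_{\mathcal P}$ has degree $\leq-2-h$ on $\ell$.

\emph{Step 3: pullback of a modular form.} Let $F$ be $m$-admissible of weight $w$. We show that $w\geq(b+2+h)m$, which is the required bound. Multiplying a power of $F$ by a modular form if necessary, we may assume that $w\geq(b+1)m$, that $m$ is even, and that the character is trivial.

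The residue identifies $p^*\lambda$ with $\mathcal O_{\mathcal P}(1)$ over the smooth members. So $p^*F$ is a nonzero rational section of $\mathcal N^{\otimes m}\otimes\mathcal O(w-bm)$. We check that it is regular along each prime divisor $\{t=0\}$. Let $\w$ be a local frame of $\mathcal O(1)$, so that
\[
p^*F=\Phi\cdot(s/\w)^{w-bm}\otimes\w^{\otimes(w-bm)}.
\]
The $L^2$ norm of the residue $\w$ is bounded below, because the members of $|-K_V|$ have constant area and equations with bounded derivatives. So $s/\w$ has at most logarithmic growth. Being holomorphic in a root of $t$, it is bounded. In case (b) of Lemma \ref{lem:local} it changes sign under monodromy, so it is $O(|t|^{1/2})$. In both cases $p^*F$ is bounded, hence regular.

Taking degrees on $\ell$ gives $w-bm\geq(2+h)m$. If $\rho=1$ and $w=\tau_dm$, our line bundle has degree $\leq0$ on $\ell$, so any two sections are proportional on $\ell$.
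\end{proof}

\section{Lattices of rank $2$}\label{sec:tables}

In this section we record the slope bounds needed in \S\ref{sec:transition}. We write $[a,e,c]$ for the lattice with a basis $u_1,u_2$ such that $u_1^2=2a$, $(u_1,u_2)=e$ and $u_2^2=2c$. Its discriminant is $\Delta=e^2-4ac$. With no extension, \eqref{eq:volume} gives
\begin{equation}\label{eq:trivial}
\sigma(S)\geq131.85/\sqrt\Delta.
\end{equation}

\subsection{Bounds from pencils}

For $S=[d,e,c]$, Proposition \ref{prop:pencil} with $H=u_1$ and $A_1=u_2$ gives $\sigma(S)\geq\tau_d-\iota e+2c$. This yields Table \ref{tab:two}.

\begin{table}[ht]\footnotesize
\caption{An entry $[d,e,c]_\tau$ means $\sigma([d,e,c])\geq\tau$.}\label{tab:two}
\begin{tabular}{rl@{\qquad}rl}\toprule
$\Delta$&&$\Delta$&\\ \midrule
24&$[3,6,1]_{33}$&64&$[9,8,0]_{25}$, $[3,8,0]_{25}$, $[4,8,0]_{24}$,\\
25&$[3,5,0]_{34}$, $[4,5,0]_{30}$, $[5,5,0]_{32}$&&$[5,8,0]_{26}$, $[7,8,0]_{26}$\\
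28&$[3,4,-1]_{35}$, $[2,6,1]_{32}$&68&$[8,6,-1]_{25}$\\
29&$[5,3,-1]_{34}$&72&$[9,6,-1]_{25}$\\
32&$[2,8,4]_{30}$&76&$[3,8,-1]_{23}$\\
33&$[3,9,4]_{30}$, $[2,5,-1]_{32}$&77&$[7,7,-1]_{25}$\\
36&$[2,6,0]_{30}$, $[3,6,0]_{31}$, $[4,6,0]_{28}$,&81&$[9,9,0]_{24}$, $[11,9,0]_{24}$\\
&$[5,6,0]_{30}$, $[6,6,0]_{29}$&84&$[5,8,-1]_{24}$\\
37&$[3,5,-1]_{32}$&93&$[11,7,-1]_{24}$\\
40&$[9,2,-1]_{29}$, $[3,8,2]_{29}$&96&$[8,8,-1]_{23}$\\
41&$[2,7,1]_{28}$&100&$[11,10,0]_{23}$, $[9,10,0]_{23}$, $[5,10,0]_{22}$\\
44&$[5,8,1]_{28}$, $[2,6,-1]_{28}$&101&$[5,9,-1]_{22}$\\
45&$[11,1,-1]_{30}$, $[9,9,1]_{26}$, $[3,9,3]_{28}$&108&$[11,8,-1]_{23}$\\
49&$[2,7,0]_{26}$, $[3,7,0]_{28}$, $[7,7,0]_{27}$&121&$[11,11,0]_{22}$\\
53&$[11,3,-1]_{28}$&125&$[11,9,-1]_{22}$\\
56&$[5,6,-1]_{28}$&144&$[11,10,-1]_{21}$\\
57&$[8,5,-1]_{26}$&165&$[11,11,-1]_{20}$\\
61&$[9,5,-1]_{26}$\\ \bottomrule
\end{tabular}
\end{table}

Let $(d;e_1,e_2,z)$ be the lattice with basis $H,A_1,A_2$ such that
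\[
H^2=2d,\qquad(H,A_i)=e_i,\qquad(A_1,A_2)=z,\qquad A_1^2=A_2^2=-2.
\]
A star means that $A_2^2=0$ instead. Proposition \ref{prop:pencil} gives $\sigma\geq\tau_d-\iota(e_1+e_2)+A_1^2+A_2^2+z$. Its hypothesis on $H$ says that the positive binary form $(H,D)^2-2dD^2$ on $\Z A_1+\Z A_2$ has minimum $>4d$. This holds throughout Table \ref{tab:three}, where the minimum is attained at $A_1$ or $A_2$. Each lattice is named by half its determinant, $N$.

\begin{table}[ht]\footnotesize
\caption{Lattices of rank $3$.}\label{tab:three}
\begin{tabular}{llc@{\qquad}llc@{\qquad}llc}\toprule
$N$&&$\sigma\geq$&$N$&&$\sigma\geq$&$N$&&$\sigma\geq$\\ \midrule
29&$(3;1,4,0)$&30&78&$(3;4,5,5)$&23&100c&$(11;2,8,2)$&21\\
31&$(2;1,5,3)$&29&88&$(11;2,9,1)^*$&21&100d&$(11;4,6,2)$&21\\
35&$(2;3,3,3)$&29&91a&$(11;3,9,2)^*$&21&104&$(3;5,5,6)$&21\\
36a&$(3;1,5,2)$&29&91b&$(2;4,5,7)$&21&106&$(11;1,8,1)$&21\\
36b&$(3;2,4,2)$&29&97&$(11;2,7,0)$&20&109&$(11;1,8,0)$&20\\
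40&$(3;1,5,1)$&28&99a&$(11;1,10,1)^*$&21&112&$(11;3,7,1)$&20\\
50a&$(3;4,5,5)^*$&25&99b&$(5;4,6,3)$&21&121&$(11;1,10,2)$&20\\
50b&$(6;4,4,3)$&26&100a&$(11;2,7,1)$&21\\
60&$(2;3,5,6)$&24&100b&$(11;5,5,2)$&21\\ \bottomrule
\end{tabular}
\end{table}

\subsection{Bounds from volumes}

The extension of $S=[a,e,c]$ with $(D,u_1)=x$ and $(D,u_2)=y$ has
\[
N=-\Delta D^2/2-ay^2+exy-cx^2,\qquad\vol=263.7\,\Delta^{-1/2}(N/\Delta)^9,
\]
the volume being halved if $2\mu=0$. Table \ref{tab:volume} lists extensions by $(x,y)$ and by the lattice of Table \ref{tab:three} in their genus; this determines $D^2$. A dagger means that $\mu$ has two primary components of order $>2$, and that we also use the extension obtained by changing the sign of one of them. That extension is locally isometric to the first. The case $2\mu=0$ occurs only for $\Delta=36$. The last column is the right hand side of \eqref{eq:volume}, rounded down.

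\begin{table}[ht]\footnotesize
\caption{Further lattices of rank $2$.}\label{tab:volume}
\begin{tabular}{rlll}\toprule
$\Delta$&$S$&extensions&$\sigma(S)>$\\ \midrule
32&$[1,0,-8]$&31$(0,1)$&28.8\\
36&$[1,6,0]$&36a$(3,0)$&28.6\\
52&$[1,0,-13]$&40$(1,5)$; 36b$(0,4)$; 35$(0,11)$; 29$(1,6)$&27.005\\
52&$[2,2,-6]$&50a$(0,1)$&24.7\\
65&$[2,1,-8]$&97$(2,0)$&19.9\\
73&$[-1,1,18]$&91b$(0,23)$&20.9\\
76&$[1,0,-19]$&91b$(1,2)$&20.9\\
80&$[1,0,-20]$&91b$(1,3)$&20.9\\
80&$[4,4,-4]$&60$(1,3)$&21.1\\
85&$[3,1,-7]$&78$(1,-2)^\dagger$&22.68\\
89&$[-1,1,22]$&121$(0,11)$&19.9\\
92&$[1,0,-23]$&91a$(0,1)$&20.7\\
97&$[-1,1,24]$&121$(0,11)$&19.9\\
100&$[4,10,0]$&100d$(2,0)$&20.7\\
100&$[7,10,0]$&97$(2,3)$&19.6\\
105&$[-1,1,26]$&91a$(0,14)^\dagger$&20.4\\
109&$[-1,1,27]$&112$(0,49)$&19.7\\
112&$[-1,0,28]$&109$(1,5)$&19.6\\
113&$[-1,1,28]$&99b$(0,41)$; 91a$(0,54)$&20.28\\
121&$[1,11,0]$&121$(1,0),(4,0)$&19.83\\
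124&$[1,0,-31]$&106$(1,7)$; 99a$(0,5),(1,26)$; 91b$(1,8),(0,23)$&20.42\\
128&$[-1,0,32]$&100a$(1,2)$; 97$(1,1),(0,15)$&19.2\\
132&$[2,2,-16]$&100c$(0,4)^\dagger$; 88$(1,6)$&19.2\\
133&$[-1,1,33]$&106$(0,50)^\dagger$; 100a$(0,10)^\dagger$&20.08\\
136&$[1,0,-34]$&121$(1,7)^\dagger$&19.4\\
136&$[3,2,-11]$&109$(0,3)^\dagger$; 99a$(3,0)^\dagger$; 91b$(1,-4)^\dagger$&19.55\\
137&$[-1,1,34]$&121$(0,11)$; 109$(0,66)$&19.22\\
141&$[-1,1,35]$&121$(0,11)^\dagger$&19.2\\
144&$[5,12,0]$&112$(1,4),(7,4)$; 100b$(-1,2)$; 99a$(4,3)$; 91a$(8,1),(6,5)$&19.1\\
148&$[1,0,-37]$&121$(1,8)$; 112$(1,31)$; 104$(1,9)$; 99a$(0,7)$&19.01\\ \bottomrule
\end{tabular}
\end{table}

The genera are identified as follows. Two even lattices of rank $3$ and determinant $2N$ are isometric over $\Z_p$ when $p\nmid N$. When $p\mid N$, they are isometric over $\Z_p$ if each contains a rank $2$ sublattice of discriminant prime to $p$ and the two discriminants have the same Kronecker symbol at $p$, since such a sublattice splits off. The sublattices spanned by pairs of basis vectors suffice for this test in all but four cases. In those cases $S$ embeds directly, as the span of the following vectors:
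\[
\begin{array}{ll}
\text{36a:}\quad H-A_1,\ A_1+A_2;&\qquad\text{36b:}\quad H,\ A_1-A_2;\\
\text{100c:}\quad H-A_2,\ A_2-A_1;&\qquad\text{100d:}\quad H+A_1,\ A_1+A_2.
\end{array}
\]

\section{The transition point}\label{sec:transition}

In this section we prove Theorems \ref{thm:transition} and \ref{thm:value}.

\subsection{Quasi-pullback of $\Phi_{12}$}

Here $E_8$ is positive-definite, with simple roots $\alpha_i$ and fundamental weights $\w_i$ in Bourbaki's numbering. Let $v\in E_8$ be a primitive vector of norm $2d$ orthogonal to exactly $2R>0$ roots. The associated quasi-pullback $F_v$ of $\Phi_{12}$ is a cusp form for $\Gamma_g$ of weight $12+R$ and character $\det$ (\cite{GHS}, \cite[\S5.1]{Ma}).

When $n(g)=0$, it is proved in \cite{GHS} that a quasi-pullback gives a cusp form of weight $\leq19$ and character $\det$, and that $\kappa(\Fg)\geq0$. So Theorem \ref{thm:transition} follows from Corollary \ref{cor:19}.

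Let $n(g)>0$ and put $k(g)=19+n(g)$. There is a vector $v$ for which $F_v$ has weight $k(g)$. For $g\leq22$ see \cite[\S5.1]{Ma}. For $g\geq23$ such vectors appear in the tables below; as they are dominant, $R$ is read off from the Dynkin diagram. By Theorem \ref{thm:ring}, Corollary \ref{cor:19} and Proposition \ref{prop:uniruled}, Theorem \ref{thm:transition} is reduced to
\begin{equation}\label{eq:goal}
\sigma_g>k(g)-1.
\end{equation}

Write $\dv(F_v)=\HH+E$. A component of $E$ comes from a root of $II_{2,26}$ with nonzero projection to $v^\perp\subset E_8\otimes\Q$. Up to sign this is the projection of some $x\in E_8$, with $x^2=2j$ and $0<r=(x,v)\leq d$. The lattice of that component is $[d,r,j-1]$ or an overlattice of it. Hence
\begin{equation}\label{eq:range}
0<\Delta=r^2-4d(j-1),\qquad0<r\leq\min(d,r_j),\qquad r_j=\max_{x^2=2j}(x,v).
\end{equation}
In particular $j\leq\lceil d/4\rceil$. For dominant $v$ the maximum $r_j$ is attained at a dominant $x$. For $j=1,\dots,12$ these are
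\begin{gather*}
\w_8;\quad\w_1;\quad\w_7;\quad\w_2,\,2\w_8;\quad\w_1+\w_8;\quad\w_6;\quad\w_3,\,\w_7+\w_8;\quad2\w_1,\,\w_2+\w_8;\\
\w_1+\w_7,\,3\w_8;\quad\w_5,\,\w_1+2\w_8;\quad\w_1+\w_2,\,\w_6+\w_8;\quad\w_3+\w_8,\,2\w_7.
\end{gather*}
In the tables we abbreviate $\w_1+\w_4+2\w_8$ to $1488$, and so on.

\begin{lemma}\label{lem:divide}
Let $g\leq48$ and $k\leq k(g)$. Suppose that, for every $m$ and every $m$-admissible form $F$ of weight $\leq km$, the divisor $\dv(F)-m\HH$ contains all components of $E$. Then every such $F$ is a constant multiple of $F_v^m$. In particular $\sigma_g\geq k$.
\end{lemma}

\begin{proof}
Let $c$ be the largest rational number with $\dv(F)-m\HH\geq cE$. After taking a power of $F$ we may assume that $c\in\Z$. If $c<m$, then $F/F_v^c$ has weight $\leq k(m-c)$ and is $(m-c)$-admissible by Lemma \ref{lem:auto}. The hypothesis applied to it contradicts the maximality of $c$. So $F/F_v^m$ is holomorphic of weight $\leq0$, and hence constant.
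\end{proof}

\subsection{The case $g\leq10$}

For $g=2$ the only component of $E$ has $\Delta=1$. By Lemma \ref{lem:restrict} and \eqref{eq:trivial}, an $m$-admissible form of weight $\leq75m$ vanishes there to order $>m$. So Lemma \ref{lem:divide} applies with $k=k(2)$.

For $3\leq g\leq10$ we have $k(g)=\tau_d$, and Proposition \ref{prop:pencil} gives $\sigma_g=k(g)$. The space $\Fg$ is dominated by a Grassmannian: a linear system $|-K_V|$ for $g=3,4,6$, the nets of quadrics for $g=5$, and the linear sections of Mukai's homogeneous variety for $g\geq7$. A general line in it is an anticanonical pencil on a general $V$. If $F$ defines an $m$-canonical form for $n=n(g)$, then $F/F_v^m$ is constant on these lines, and hence constant. So $\kappa(\F_{g,n(g)})=0$.

\subsection{The cases $g=11$, $13\leq g\leq22$ and $g=42,45,46,48$}

We verify the hypothesis of Lemma \ref{lem:divide} with $k$ as in Table \ref{tab:E}. This proves \eqref{eq:goal}. For $g\leq22$ we have $k=k(g)$, so it also proves $\kappa(\F_{g,n(g)})=0$.

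\begin{table}[ht]\footnotesize
\caption{The last column lists the $\Delta$ in \eqref{eq:range} with $131.85/\sqrt\Delta\leq k$.}\label{tab:E}
\begin{tabular}{rlllp{5.6cm}}\toprule
$g$&$v$&$k$&$r_1,r_2,\dots$&$\Delta$\\ \midrule
11&5&28&5,8,10&24, 25\\
13&38&28&6,9,11&25, 33, 36\\
14&27&28&6,9,12,14&25, 29, 36, 40\\
15&16&27&6,10,12,14&25, 28, 32, 36, 44\\
16&4&26&6,10,12,15&36, 40, 45\\
17&58&25&7,10,13,15&33, 36, 41, 49\\
18&128&27&7,11,13,16,18&25, 32, 33, 36, 49, 52, 53\\
19&37&24&7,11,14,16,18&36, 40, 49, 52\\
20&26&25&7,11,14,17,18&28, 36, 44, 45, 49, 61\\
21&15&24&7,12,14,17,19&36, 41, 49, 64\\
22&168&25&8,12,15,17,20,22&28, 36, 37, 49, 57, 60, 64\\ \midrule
42&125&20.01&10,17,20,25,27,30,33,35,37,40,42&45, 49, 57, 61, 64, 72, 73, 77, 80, 81, 84, 92, 100, 105, 124, 125, 133\\
45&367&19.01&11,17,22,25,28,32,34,36,39,41,43&49, 64, 80, 81, 89, 97, 100, 113, 121, 132, 144\\
46&257&19.01&11,17,22,26,28,32,34,37,39,42,43,45&49, 61, 64, 76, 81, 85, 100, 109, 121, 124, 136, 144\\
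48&1488&19.01&12,18,22,26,30,32,35,38,40,42,44,47&49, 53, 56, 61, 64, 65, 68, 72, 81, 84, 89, 96, 97, 100, 101, 108, 112, 121, 128, 136, 141, 144, 148\\ \bottomrule
\end{tabular}
\end{table}

By Lemma \ref{lem:restrict}, a component with lattice $S$ satisfies the hypothesis if $\sigma(S)>k$. If the component lies in $\HH$, which means $\Delta=d$, we need $\sigma(S)>k+1$ instead. That case is covered by \eqref{eq:trivial} for $d=13,17,21$, and by Table \ref{tab:two} for $d=41,45$. Proper overlattices have discriminant $\leq\Delta/4$ and are covered by \eqref{eq:trivial}.

There remain the lattices $[d,r,j-1]$ with $\Delta$ in the last column of Table \ref{tab:E}. Compare their contents and genus characters with those in Tables \ref{tab:two} and \ref{tab:volume}. With two exceptions, each lies in the genus of an entry which gives $\sigma>k$. For the exceptions we suppose that an $m$-admissible form $F$ of weight $w\leq km$ does not vanish on the hyperplane $Z$ in question, and we apply Lemma \ref{lem:volume} to $F|_Z$.

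\smallskip
\underline{$g=22$, $S=[21,12,1]\simeq[1,0,-15]$.}
The vectors $A_1+A_2$ and $H-3A_1-5A_2$ exhibit the lattice 50b as an extension of $S$. Its slope is $\geq26$, so $F|_Z$ vanishes to order $\geq m$ along its divisor. The extension of $[21,12,1]$ with $(x,y)=(8,2)$ and $D^2=0$ has $N=44$. Its divisor lies on hyperplanes of $\D_g$ with lattice $[21,8,0]$, again of slope $\geq26$. So $F|_Z$ vanishes to order $\geq m$ there too. Then
\[
\frac wm\geq\frac{263.7}{\sqrt{60}}\Bigl(\frac12+\Bigl(\frac{50}{60}\Bigr)^9+\Bigl(\frac{44}{60}\Bigr)^9\Bigr)>25.7,
\]
a contradiction.

\smallskip
\underline{$g=46$, $S=[45,42,9]\simeq[9,12,0]$.}
The four extensions of $[9,12,0]$ with $N=99$ and $(x,y)=(9,1),(3,5),(5,3),(1,3)$ lie in the genus of 99a. So $F|_Z$ vanishes to order $\geq1.99m$ along their divisors. The extensions of $[45,42,9]$ with $(x,y,D^2)=(26,12,6)$, $(22,10,4)$, $(11,5,0)$ are distinct and have $N=108,96,96$. Their divisors lie on hyperplanes of $\D_g$ with lattices $[45,26,3]$, $[45,22,2]$, $[45,11,0]$. By Table \ref{tab:volume} these have slopes $>19.55$, $20.42$, $19.83$. Hence
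\[
\frac wm\geq\frac{263.7}{12}\Bigl(\frac12+4\cdot1.99\Bigl(\frac{99}{144}\Bigr)^9+0.54\Bigl(\frac{108}{144}\Bigr)^9+(1.41+0.82)\Bigl(\frac{96}{144}\Bigr)^9\Bigr)>19.1,
\]
again a contradiction.

\subsection{The case $23\leq g\leq40$}

Here we apply \eqref{eq:volume} to $\langle2d\rangle$ itself. In the next table $\Delta_r$ denotes the extension $[d,r,(r^2-\Delta)/4d]$, whose volume is $211.8\,(2d)^{-1/2}(\Delta/4d)^{19/2}$. Its slope is bounded in Table \ref{tab:two} or \ref{tab:volume}. In each case the result gives \eqref{eq:goal}.

\begin{center}\footnotesize
\begin{tabular}{rlll@{\qquad}rlll}\toprule
$g$&$v$&extensions&$\sigma_g>$&$g$&$v$&extensions&$\sigma_g>$\\ \midrule
23&48&$121_{11}$&21.9&32&488&$125_1$&21.7\\
24&57&$93_1$&23.7&33&126&$144_4$&20.9\\
25&127&$100_2$&22.8&34&35&$121_{11}$&21.2\\
26&36&$101_1$&21.7&35&368&$137_1,137_{33}$&19.1\\
27&378&$108_2$&22.8&36&258&$144_2$&20.7\\
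28&268&$85_{25},81_9,76_{20},64_8,61_{13}$&22.04&37&148&$121_{11},121_{29}$&19.1\\
29&158&$113_1$&20.08&38&157&$137_{27},121_{11},101_{29}$&19.05\\
30&238&$100_{10},93_{21}$&22.4&39&237&$137_{17},137_{21},121_{11},121_{27}$&19.07\\
31&47&$136_4$&19.3&40&46&$165_3$&19.8\\ \bottomrule
\end{tabular}
\end{center}

\subsection{The case $g=12$}

Proposition \ref{prop:pencil} gives $\sigma_{12}=33=k(12)$, which finishes the proof of Theorem \ref{thm:transition}. It remains to compute $\kappa(\F_{12,14})$.

Let $W=G(3,\bigwedge^2\C^7)$, and let $W^\circ\subset W$ be the open set of nets defining smooth Fano threefolds $V$ of genus $12$. By Mukai, $\F_{12}$ is birational to the bundle of linear systems $|-K_V|\simeq\proj^{13}$ over the $6$-dimensional quotient $W/{\rm SL}_7$ (\cite{Mu}; see also \cite{BKM}, \cite[\S5.2]{Ma}). Ratios of pluricanonical forms are constant on the fibers by Proposition \ref{prop:pencil}. So $\kappa(\F_{12,14})\leq6$.

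Every surface in $\F_{12}$ is an anticanonical divisor of some $V$ from $W^\circ$, unless it lies on one of the eleven divisors with lattice $[11,r,j-1]$, where
\[
j=1,\ 1\leq r\leq6;\qquad j=2,\ r=7,8,9;\qquad j=3,\ r=10,11
\]
(\cite{Mu}, \cite[\S2]{GLT}). Consider $v_1=\w_1+\w_2$ and $v_2=\w_6+\w_8$. Both have norm $22$ and give quasi-pullbacks $F_1,F_2$ of weight $33$, with $(r_1,r_2,r_3)=(5,9,10)$ and $(6,8,11)$ respectively. In particular $F_1/F_2$ is not constant. Moreover, $F_1F_2$ vanishes on all eleven divisors. Indeed, roots pair with $v_2$ to each of $1,\dots,6$. The norm $4$ vectors $\w_1$, $\w_1-\alpha_1$ and $\w_1-\alpha_1-\alpha_2-\alpha_3-\alpha_4$ pair with $v_1$ to $9,8,7$. Finally $(\w_7,v_1)=10$ and $(\w_7,v_2)=11$.

An invariant regular function $\phi$ on $W^\circ$ defines a rational function on $\F_{12}$ with poles only along the eleven divisors. For large $l$ the form $\phi\cdot(F_1F_2)^l$ is therefore holomorphic, and it is $2l$-admissible by Lemma \ref{lem:auto}. By Theorem \ref{thm:ring}, $\phi$ is a ratio of pluricanonical forms on a smooth projective model of $\F_{12,14}$.

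It remains to see that there are enough such $\phi$. The function $F_1/F_2$ descends to $W$. It is regular on $W^\circ$, because a very general anticanonical surface of any $V$ has Picard number $1$. As it is not constant, $W\setminus W^\circ$ contains an invariant hypersurface. The homogeneous coordinate ring of $W$ is factorial and ${\rm SL}_7$ has no nontrivial character. So this hypersurface has an invariant equation $\theta$, and every invariant rational function is a ratio of two invariant forms whose common degree may be taken divisible by $\deg\theta$. Dividing both by a power of $\theta$, we see that the functions $\phi$ generate the function field of $W/{\rm SL}_7$. Hence $\kappa(\F_{12,14})=6$, and Theorem \ref{thm:value} is proved. \qed

\end{document}
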